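\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{sectheorem}{Theorem}[section]
\newtheorem{seclemma}[sectheorem]{Lemma}
\newtheorem{secclaim}[sectheorem]{Claim}
\newtheorem{secfact}[sectheorem]{Fact}
\newtheorem{secdefinition}[sectheorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\poly}{\operatorname{poly}}

\title{Exponential Lower Bounds for Polynomial Secret Sharing}
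\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the first exponential lower bounds for secret-sharing schemes whose shares are polynomials of degree $d\ge2$ in the dealer's randomness. For every constant $d$ and almost all access structures on $n$ parties, such a scheme needs shares of $2^{n/(d+1)-O(\log n)}$ bits, over any finite field and even with constant error. This answers a question of Paskin-Cherniavsky and Radune and of Beimel, Othman and Peter, and the exponent is optimal for $d=2$. The obstacle was that the dealer may use arbitrarily many random field elements, so the schemes could not be counted. We remove it with the \emph{input reduction} technique that Chattopadhyay, Goodman and Gurumukhani introduced to extract randomness from polynomial sources.

We also show that large fields do not help. If the secret is a field element and the shares have total degree $d$, then almost all access structures require \emph{information ratio} $2^{\Omega(n/d)}$, however large the field is. Finally, we obtain tight bounds for conditional disclosure of secrets with quadratic messages, and we show that Hamiltonicity has no constant-degree scheme with polynomial-size shares unless the polynomial hierarchy collapses.
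\end{abstract}

\section{Introduction}

Secret sharing lets a dealer distribute a secret among $n$ parties so that some coalitions can recover it and the others learn nothing \cite{Sha79,Bla79,ISN87}. It underlies secure multiparty computation and threshold cryptography. Its main complexity measure is the size of the shares, which is poorly understood. Every access structure can be realized with shares of $1.5^{n+o(n)}$ bits \cite{LV18,AN21}. The classical lower bound on the total share size is $\Omega(n^2/\log n)$ \cite{Csi96}, and no exponential lower bound is known.

We begin with the definition. An \emph{access structure} is a family $\Gamma$ of subsets of $[n]$ that is closed under taking supersets.

\begin{definition}[Secret sharing]
A scheme $P$ takes a secret $s$ from a finite set $K$ with $|K|\ge2$ and a uniformly random string $r$, and gives party $i$ the share $P_i(s,r)$. Write $P_T=(P_i)_{i\in T}$. The scheme \emph{realizes $\Gamma$ with error $\eps$} if the following hold.
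\begin{enumerate}
\item For each $T\in\Gamma$ there is a function $\Rec_T$ with $\Pr_r[\Rec_T(P_T(s,r))=s]\ge1-\eps$ for all $s\in K$.
\item For each $T\notin\Gamma$ and all $s,s'\in K$, the distributions of $P_T(s,r)$ and $P_T(s',r)$ are within statistical distance $\eps$.
\end{enumerate}
The scheme is \emph{perfect} if $\eps=0$.
\end{definition}

\paragraph{Polynomial sharing}
Exponential lower bounds are known for \emph{linear} schemes. However, the best constructions are not linear, so these bounds do not apply to them. Paskin-Cherniavsky and Radune \cite{PR20} proposed the natural next class.

\begin{definition}[Polynomial schemes]
A scheme has \emph{degree $d$} over $\F_q$ if $r$ is uniform in $\F_q^m$, each share $P_i(s,r)$ lies in some $\F_q^{a_i}$, and for every fixed $s$ each coordinate of each share is a polynomial of degree at most $d$ in $r$. Its \emph{length} is $S=\sum_i a_i$ and its \emph{total share size} is $S\log q$ bits.

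The scheme is a \emph{scalar scheme of total degree $d$} if, in addition, $K=\F_q$ and each coordinate is a polynomial of total degree at most $d$ in $(s,r)$. Its \emph{information ratio} is then $\max_i a_i$.
\end{definition}

The number $m$ of random elements and the functions $\Rec_T$ are unrestricted. The class contains all linear and multilinear schemes. It also contains schemes based on quadratic residuosity, for access structures that are not believed to have efficient linear schemes \cite{BI05,BOP21}. The following problem was raised in \cite{PR20} and again by Beimel, Othman and Peter \cite{BOP21}.

\begin{center}
\emph{Prove strong lower bounds on the share size of degree $d$ schemes, for $d\ge2$.}
\end{center}

\paragraph{Related work}
For linear schemes, counting gives exponential bounds for almost all access structures \cite{BGW99,RBG01}, and exponential bounds are also known for explicit ones \cite{PR18}. Larsen and Simkin \cite{LS20} proved a tradeoff between share size and the complexity of \emph{reconstruction}. In the same spirit, \cite{BOP21} proved a $2^{n/(d+1)-o(n)}$ bound over a fixed field when the functions $\Rec_T$ have degree $d$. They also gave evidence that low-degree sharing is more powerful than low-degree reconstruction.

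For low-degree sharing, \cite{PR20} obtained lower bounds for certain subclasses, which they showed to be equivalent to multilinear schemes or to be trivial. They observed that a good bound on $m$ would give a lower bound by counting, but their bounds on $m$ are at least exponential in the share size. One can always shrink the randomness of a protocol by subsampling \cite{New91,AV19}, but this does not preserve the degree. More recently, Beimel, Farr\`as and Moya \cite{BFM25} related ideal polynomial schemes over large fields to algebraic matroids.

To our knowledge, no exponential lower bound was known for any $d\ge2$, even for perfect schemes over $\F_2$.

\subsection{Our results}

All our lower bounds allow error $1/6$, so they apply in particular to perfect schemes. Our main theorem answers the problem above.

\begin{theorem}[Share size, informal version of Theorem~\ref{thm:main}]\label{thm:i-main}
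For almost all access structures on $n$ parties and all $d\ge1$, every degree $d$ scheme over any finite field has total share size at least $\Omega(2^{n/(d+1)}/n)-n$.
\end{theorem}

The bound is superpolynomial whenever $d=o(n/\log n)$. It holds even for the Shannon entropy of the shares, so compressing the polynomial values does not help. The exponent is optimal for $d=2$, since almost all access structures have quadratic schemes with share size $2^{n/3+o(n)}$ \cite{BOP21}. Almost all access structures also have unrestricted schemes with share size $2^{\tilde O(\sqrt n)}$ \cite{LVW18,BF20}. Theorem~\ref{thm:i-main} therefore separates every constant degree from general secret sharing.

The idea behind the proof comes from randomness extraction. Chattopadhyay, Goodman and Gurumukhani \cite{CGG24} needed to count the distributions sampled by low-degree maps with arbitrarily many inputs. They showed that one can restrict such a map to a random affine subspace whose dimension depends only on the output. We apply this to the dealer.

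\begin{lemma}[Randomness reduction, informal version of Theorem~\ref{thm:randomness}]\label{lem:i-randomness}
Every degree $d$ scheme of length $S$ can be made to use only $S+O(\log(|K|/\delta))$ random field elements. Its degree and share sizes do not increase, and its error grows by at most $\delta$.
\end{lemma}

Theorem~\ref{thm:i-main} counts bits, so it says nothing about the information ratio once a single field element is exponentially long. Our second theorem covers this case.

\begin{theorem}[Information ratio, informal version of Theorem~\ref{thm:ratio}]\label{thm:i-ratio}
For every constant $d$ and almost all access structures on $n$ parties, every scalar scheme of total degree $d$, over any finite field, has information ratio at least $2^{n/(d+3)-O(\log n)}$.
\end{theorem}

Next we consider conditional disclosure of secrets (CDS) \cite{GIKM00}, the main building block of recent secret-sharing schemes.

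\begin{theorem}[CDS, informal version of Theorem~\ref{thm:cds}]\label{thm:i-cds}
For constants $k\ge2$ and $d\ge1$ and almost all $f:[N]^k\to\zo$, every $k$-server CDS protocol for $f$ with degree $d$ messages communicates $\Omega(N^{(k-1)/(d+1)})$ bits.
\end{theorem}

For $d=2$ this matches the $O(N^{(k-1)/3})$ protocols of \cite{LVW17,BOP21}, which were previously known to be optimal among protocols with quadratic reconstruction. The bound also limits the degree of more efficient protocols. Quasipolynomial-size protocols were recently announced for the stronger model of private simultaneous messages \cite{PSM26}. By Theorem~\ref{thm:cds}, CDS for all $n$-bit functions with quasipolynomial communication requires degree $n/\poly(\log n)$.

These results are proved by counting and do not name a hard access structure. We can name one under a standard assumption.

\begin{theorem}[An explicit access structure, informal version of Theorem~\ref{thm:ham}]\label{thm:i-ham}
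Unless $\mathsf{NP}\subseteq\mathsf{coNP}/\mathrm{poly}$, Hamiltonicity has no constant-degree scheme with shares of polynomial size.
\end{theorem}

We do not bound the information ratio when the secret is an arbitrarily long \emph{vector} of field elements. In that regime almost all access structures have multilinear schemes with polynomial ratio \cite{BF20}, so a statement like ours would be false.

\paragraph{Organization}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:size} proves Lemma~\ref{lem:i-randomness} and Theorems~\ref{thm:i-main}, \ref{thm:i-cds} and~\ref{thm:i-ham}. Section~\ref{sec:ratio} proves Theorem~\ref{thm:i-ratio}. Section~\ref{sec:open} lists open problems.

\section{Overview of our techniques}\label{sec:overview}

\subsection{Input reduction}

There are at least $2^{2^n/(n+1)}$ access structures, so it suffices to show that there are few short schemes. A linear dealer with $S$ outputs needs at most $S$ random elements, by linear algebra. No such exact statement holds for distributions sampled in degree two. The single bit $r_1r_2+\dots+r_{m-1}r_m$ has bias $2^{-m/2}$, and it cannot be sampled exactly from fewer than $m/2$ random bits.

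For a lower bound, however, we need not preserve perfect security. We only need to be able to tell the authorized sets from the unauthorized ones, and this survives a small change in the distribution of the shares. So we replace $r$ by $A(y)$, where $A:\F_q^\ell\to\F_q^m$ is a random affine map, fixed once and for all, and $y$ is the new randomness. The degree does not increase. The $q^\ell$ points $A(y)$ are pairwise independent, so they approximate any distribution with far fewer than $q^\ell$ outcomes. Hence $\ell=S+O(1)$ suffices for a pair of secrets.

\subsection{Counting schemes}

The reduced scheme has $O(S^{d+1})$ coefficients. Over $\F_2$ this gives $S^{d+1}\ge 2^n/\poly(n)$ at once.

Two refinements give the general statement. First, as in \cite{CGG24}, the dimension can depend on the entropy of the output and not on its length. We then shorten each share by a linear map that is injective on its possible values. Second, we need only preserve the view of each relevant coalition. In CDS a coalition sees $k$ of the $kN$ possible messages, so $\ell$ is proportional to the communication plus $k\log N$. This is what makes the CDS bound tight for $d=2$.

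\subsection{Large fields}

If $q$ is huge, there are too many choices for even one coefficient. After input reduction, though, the number of variables is $O(S)$. We can therefore bound the degrees of all algebraic relations among the shares in terms of $S$ and $d$ alone. This yields a threshold $Q=2^{O(S^2\log(2d))}$. For $q<Q$ we count coefficients directly. For $q\ge Q$ we show that a set is authorized exactly when the secret is algebraic over its shares. We then count the possible patterns of algebraic dependence, over all fields at once, by adapting the zero-pattern arguments of \cite{RBG01,Nel18}.

\section{Preliminaries}\label{sec:prelims}

Logarithms are in base $2$ unless a base is shown, and $d\ge1$ throughout.

\subsection{Probability and polynomials}

We write $|\X-\Y|$ for statistical distance, $H(\X)$ for Shannon entropy, and $\U_m$ for a uniform element of $\F_q^m$. Applying a function cannot increase statistical distance or entropy. There are $\binom{u+d}{d}\le(u+1)^d$ monomials of degree at most $d$ in $u$ variables.

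\begin{secfact}[Schwartz--Zippel]\label{fact:sz}
A nonzero polynomial of degree at most $d$ over $\F_q$ vanishes on at most a $d/q$ fraction of its inputs.
\end{secfact}

We use the following standard facts about transcendence bases.

\begin{secfact}\label{fact:trans}
Let $\F$ be a field. Any algebraically independent family in $\F[x_1,\dots,x_u]$ can be extended to a transcendence basis of $\F(x_1,\dots,x_u)$, which has $u$ members, by adding some of the variables. A family that is algebraically independent over a subfield $E$ remains so over every algebraic extension of $E$.
\end{secfact}

\subsection{Patterns of a scheme}

We fix two distinct secrets of a scheme $P$, call them $0$ and $1$, and put
\[
\Delta_T(P)=|P_T(0,\U_m)-P_T(1,\U_m)|.
\]
If $P$ realizes $\Gamma$ with error $\eps$, then $\Delta_T(P)\le\eps$ for $T\notin\Gamma$. For $T\in\Gamma$, the event $\Rec_T=0$ shows that $\Delta_T(P)\ge1-2\eps$.

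\begin{secdefinition}[Pattern and entropy]
Let $\cF$ be a nonempty family of subsets of $[n]$. A scheme $P$ has \emph{pattern} $\varphi:\cF\to\zo$ if $\Delta_T(P)\ge2/3$ whenever $\varphi(T)=1$, and $\Delta_T(P)\le1/6$ whenever $\varphi(T)=0$. The \emph{entropy of $P$ on $\cF$} is the maximum of $H(P_T(s,\U_m))$ over $T\in\cF$ and $s\in\zo$. When $\cF$ is not mentioned, it consists of all subsets of $[n]$.
\end{secdefinition}

Thus a scheme that realizes $\Gamma$ with error $1/6$ has the indicator of $\Gamma$ as its pattern. Its entropy is at most its total share size.

\begin{secfact}\label{fact:many}
Let $M_n=\binom{n}{\lfloor n/2\rfloor}\ge 2^n/(2n)$. There are at least $2^{M_n}$ access structures on $n$ parties.
\end{secfact}

Indeed, any family of sets of size $\lfloor n/2\rfloor$, together with all larger sets, is an access structure.

\section{Bounding the share size}\label{sec:size}

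\subsection{Input reduction}

We first show that a polynomial dealer needs little randomness.

\begin{sectheorem}[Randomness reduction]\label{thm:randomness}
Let $P$ be a degree $d$ scheme over $\F_q$ of length $S$, with secret set $K$, that realizes $\Gamma$ with error $\eps$. Let $0<\delta<1$, and let $\ell\ge S+2\log_q(|K|/\delta)$ be an integer. Then there is an affine map $A:\F_q^\ell\to\F_q^m$ such that $P'(s,y)=P(s,A(y))$ realizes $\Gamma$ with error $\eps+2\delta$.
\end{sectheorem}

An affine substitution increases neither the degree in the randomness nor the total degree. It also preserves perfect correctness, because $P'$ only outputs shares that $P$ could output.

The proof uses the following version of the input reduction lemma of \cite{CGG24}. They work over $\F_2$, condition on a random linear function of the input, and apply the leftover hash lemma. We parametrize the subspace directly, which handles all fields and many functions at once. Other variants appear in \cite{BKMO26,CGZ26}.

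\begin{seclemma}[Input reduction]\label{lem:input}
Let $f_1,\dots,f_t$ be arbitrary functions on $\F_q^m$, and let $0<\delta<1$.
\begin{enumerate}
\item If each $f_j$ takes at most $V$ values and $q^\ell\ge t^2V/\delta^2$, then some affine map $A:\F_q^\ell\to\F_q^m$ satisfies $|f_j(A(\U_\ell))-f_j(\U_m)|\le\delta$ for all $j$.
\item If $H(f_j(\U_m))\le h$ for each $j$ and $q^\ell\ge t^2\,2^{h/\delta+1}/\delta^2$, then some affine map $A:\F_q^\ell\to\F_q^m$ satisfies $|f_j(A(\U_\ell))-f_j(\U_m)|\le2\delta$ for all $j$.
\end{enumerate}
\end{seclemma}

\begin{proof}
For a fixed $j$, write $p_z=\Pr[f_j(\U_m)=z]$ and $\hat p_z=\Pr[f_j(A(\U_\ell))=z]$, where the second probability is over $\U_\ell$ only.

For the first part, let $A(y)=By+b$ with a uniformly random matrix $B$ and vector $b$. The points $A(y)$ are uniform and pairwise independent. Hence $\hat p_z$ has mean $p_z$ and variance at most $p_z/q^\ell$. By Cauchy--Schwarz,
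\[
\E_A\Big[\frac12\sum_z|\hat p_z-p_z|\Big]\le\frac12\sum_z\sqrt{p_z/q^\ell}\le\frac12\sqrt{V/q^\ell}\le\frac{\delta}{2t}.
\]
Summing over $j$ shows that for some $A$ the $t$ distances add up to at most $\delta$.

For the second part, call $z$ \emph{light} if $p_z<2^{-h/\delta}$. Markov's inequality, applied to $\log(1/p_z)$, shows that the light values have total probability $p_*\le\delta$. Let $\bar f_j$ be $f_j$ with all light values replaced by one new symbol. It takes at most $2^{h/\delta}+1\le2^{h/\delta+1}$ values, so the first part gives a map $A$ that works for all $\bar f_j$. With $\hat p_*=\sum_{z\text{ light}}\hat p_z$, we have
\[
\frac12\sum_{z\text{ light}}|\hat p_z-p_z|\le\frac12(\hat p_*+p_*)\le\frac12|\hat p_*-p_*|+\delta.
\]
So the distance for $f_j$ exceeds the distance for $\bar f_j$ by at most $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:randomness}]
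Apply the first part of Lemma~\ref{lem:input} to the $|K|$ functions $P(s,\cdot)$, with $V=q^S$. For each secret, the joint distribution of the shares moves by at most $\delta$. The correctness error therefore grows by at most $\delta$, and the privacy error by at most $2\delta$.
\end{proof}

The second part of the lemma gives a normal form whose size depends on the entropy of the scheme. Define
\[
L=L(h,\cF,d)=101h+2\log|\cF|+\log d+18.
\]

\begin{seclemma}[Normal form]\label{lem:normal}
Let $P$ be a degree $d$ scheme over any finite field, with entropy at most $h$ on $\cF$. Then there are a prime power $q$, an integer $\ell\ge1$ with $\ell\log q\le L$, and a degree $d$ scheme $P'$ over $\F_q$ with secrets $\zo$, such that:
\begin{enumerate}
\item $P'$ uses $\ell$ random field elements, and each share has $2\ell+2$ coordinates;
\item $|\Delta_T(P')-\Delta_T(P)|\le0.04$ for every $T\in\cF$.
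\end{enumerate}
\end{seclemma}

\begin{proof}
Discard all secrets other than $0$ and $1$. Give the share $0$ to every party that lies in no member of $\cF$. We now shrink the field, the randomness and the shares, in that order.

Suppose that the field has order $q>d\,2^h$. By Fact~\ref{fact:sz}, a nonconstant polynomial of degree at most $d$ takes each value with probability at most $d/q$, so its entropy exceeds $h$. Hence every share is constant for each fixed secret. Replace $P$ by the scheme over $\F_2$ that gives a party $s$ if its two constant shares differ, and $0$ otherwise. The new scheme has entropy $0$ and the same values $\Delta_T$. In all cases we may now assume that
\[
\log q\le h+\log d+1.
\]

Next apply the second part of Lemma~\ref{lem:input}, with $\delta=1/100$, to the $2|\cF|$ functions $P_T(s,\cdot)$. Take the least $\ell$ with $q^\ell\ge10^4\,|\cF|^2\,2^{100h+3}$. Then $\ell\ge1$ and
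\[
\ell\log q\le100h+2\log|\cF|+17+\log q\le L.
\]
After substituting the affine map, each of these distributions has moved by at most $0.02$. So each $\Delta_T$ has changed by at most $0.04$.

Over both secrets, the share of party $i$ now takes at most $2q^\ell$ values. These form fewer than $2q^{2\ell}$ unordered pairs. A random linear map into $\F_q^{2\ell+2}$ merges a given pair with probability $q^{-2\ell-2}$, so some linear map is injective on these values. Apply such a map to each party's share. This does not increase the degree and does not change any $\Delta_T$.
\end{proof}

\subsection{Existential results}

We can now count.

\begin{seclemma}[Few patterns]\label{lem:count}
Fix $n,\cF,d$ and $h\ge0$. Over all finite fields together, the degree $d$ schemes with entropy at most $h$ on $\cF$ have at most $2^{9n(L+1)^{d+1}}$ patterns on $\cF$.
\end{seclemma}

\begin{proof}
Let $P$ have pattern $\varphi$, and let $P'$ be its normal form from Lemma~\ref{lem:normal}. Then $\varphi(T)=1$ exactly when $\Delta_T(P')>1/2$. So it suffices to count normal forms.

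There are at most $L\,2^L\le2^{2L}$ choices of $(q,\ell)$. Given these, $P'$ consists of $2n(2\ell+2)$ polynomials, each with at most $(\ell+1)^d\le(L+1)^d$ coefficients. Since $(2\ell+2)\log q\le4L$, there are at most $2^{8nL(L+1)^d}$ choices of coefficients. Finally, $2L+8nL(L+1)^d\le9n(L+1)^{d+1}$.
\end{proof}

This yields the formal version of Theorem~\ref{thm:i-main}.

\begin{sectheorem}\label{thm:main}
For all but an $n\,2^{-M_n/2}$ fraction of the access structures $\Gamma$ on $n$ parties, the following holds for every $d\ge1$. Every degree $d$ scheme, over any finite field, that realizes $\Gamma$ with error $1/6$ has entropy, and hence total share size, greater than
\[
h_d=10^{-3}\left(\frac{2^n}{n^2}\right)^{1/(d+1)}-n.
\]
\end{sectheorem}

\begin{proof}
There is nothing to prove if $h_d<0$, which is the case for all $d>n$. Fix $d\le n$ with $h_d\ge0$, and apply Lemma~\ref{lem:count} with $h=h_d$ and $|\cF|=2^n$. Since $2n+\log d+19\le101n$, we have
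\[
L+1\le0.101\,(2^n/n^2)^{1/(d+1)}.
\]
As $d+1\ge2$, it follows that
\[
9n(L+1)^{d+1}\le9\cdot0.101^2\cdot\frac{2^n}{n}\le\frac{M_n}{2}.
\]
So at most $2^{M_n/2}$ access structures have a degree $d$ scheme of entropy at most $h_d$. Sum over $d\le n$ and compare with Fact~\ref{fact:many}.
\end{proof}

\subsection{Conditional disclosure of secrets}

In a $k$-server CDS protocol for $f:[N]^k\to\zo$, the servers hold a common secret $s$ and common randomness $r$. Server $j$ also holds an input $x_j$, and it sends one message $P_{j,x_j}(s,r)$ to a referee who knows $x=(x_1,\dots,x_k)$. The $k$ messages must determine $s$ if $f(x)=1$ and hide $s$ if $f(x)=0$. We define the error and the degree as for secret sharing. The messages may depend arbitrarily on the inputs. The \emph{communication} is the maximum total length of the $k$ messages, in bits.

\begin{sectheorem}\label{thm:cds}
Let $k,N\ge2$ and $d\ge1$. For all but a $2^{-N^k/2}$ fraction of the functions $f:[N]^k\to\zo$, every degree $d$ CDS protocol for $f$ with error $1/6$, over any finite field, has communication greater than
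\[
h=\frac1{101}\left(\Big(\frac{N^{k-1}}{18k}\Big)^{1/(d+1)}-2k\log N-\log d-19\right).
\]
\end{sectheorem}

\begin{proof}
Assume that $h\ge0$. View a protocol as a scheme for the $kN$ parties $(j,a)\in[k]\times[N]$. Let $\cF$ consist of the $N^k$ sets $\{(1,x_1),\dots,(k,x_k)\}$. The scheme has pattern $f$ on $\cF$, and its entropy on $\cF$ is at most the communication. Our choice of $h$ gives $9kN(L+1)^{d+1}=N^k/2$. By Lemma~\ref{lem:count}, at most $2^{N^k/2}$ of the $2^{N^k}$ functions have a protocol with communication at most $h$.
\end{proof}

\subsection{An explicit access structure}

Vaikuntanathan and Vasudevan \cite{VV15} showed that an \emph{efficient} dealer places the access structure in statistical zero knowledge. The normal form makes every constant-degree dealer with short shares efficient, so their argument applies. We need the following result.

\begin{sectheorem}[\cite{SV03,For87,AH91}]\label{thm:sd}
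Let $0<\beta<\alpha^2<1$ be constants with $\alpha>0$. Consider the promise problem of deciding whether the output distributions of two given circuits have statistical distance at least $\alpha$ or at most $\beta$. This problem is in $\mathsf{AM}\cap\mathsf{coAM}$, and hence in $\mathsf{coNP}/\mathrm{poly}$.
\end{sectheorem}

In the access structure $\mathsf{Ham}_v$, the parties are the $n=\binom v2$ edges of the complete graph on $v$ vertices. A set of edges is authorized if it contains a Hamiltonian cycle.

\begin{sectheorem}\label{thm:ham}
Let $d$ be a constant. Suppose that, for every $v$, some degree $d$ scheme of entropy $\poly(v)$, over some finite field, realizes $\mathsf{Ham}_v$ with error $1/6$. Then $\mathsf{NP}\subseteq\mathsf{coNP}/\mathrm{poly}$.
\end{sectheorem}

\begin{proof}
Apply Lemma~\ref{lem:normal} to the family of all sets, so that $L=\poly(v)$. The normal form $P'$ and a representation of its field take $\poly(v)$ bits, which we use as advice. Given a graph $T$, we can construct in polynomial time two Boolean circuits that sample $P'_T(0,\U_\ell)$ and $P'_T(1,\U_\ell)$, each to within distance $0.01$. If $T$ is Hamiltonian, their outputs are at distance at least $2/3-0.06>0.6$. Otherwise the distance is at most $1/6+0.06<0.25$. Since $0.25<0.6^2$, Theorem~\ref{thm:sd} puts Hamiltonicity in $\mathsf{coNP}/\mathrm{poly}$.
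\end{proof}

\section{Bounding the information ratio}\label{sec:ratio}

We now bound the number of field elements in the shares, independently of the size of the field.

\subsection{A warm-up via quadratic residues}

Such a bound must use the fact that the secret ranges over the field. For one-bit secrets, the quadratic residuosity scheme of Beimel and Ishai \cite{BI05} can store an entire truth table in one coefficient.

\begin{secclaim}
Let $f:[N]^2\to\zo$, and let $p$ be a sufficiently large prime. Then $f$ has a degree $2$ CDS protocol over $\F_p$, with secrets $\zo$ and error $1/p$, in which each server sends one field element.
\end{secclaim}

\begin{proof}
It is a standard consequence of Weil's bound that, for large $p$, every sign pattern of length $N^2$ occurs among the Legendre symbols of consecutive residues. Choose $c$ so that $w_{xy}=c+x+Ny$ is always nonzero, and is a nonsquare exactly when $f(x,y)=1$. With common randomness $r,z$, the servers send
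\[
z+r^2\big(1-s+s(c+x)\big)\qquad\text{and}\qquad-z+r^2sNy.
\]
This pair is uniform subject to its sum, which is $r^2$ if $s=0$ and $r^2w_{xy}$ if $s=1$. If $w_{xy}$ is a square, the two distributions coincide. Otherwise the Legendre symbol of the sum reveals $s$, unless $r=0$.
\end{proof}

\subsection{Scalar schemes are long over every field}

We show that this cannot happen for scalar schemes.

\begin{sectheorem}\label{thm:ratio}
There is an absolute constant $c>0$ such that, for all but an $n\,2^{-M_n/2}$ fraction of the access structures $\Gamma$ on $n\ge2$ parties, the following holds for every $d\ge1$. Every scalar scheme of total degree $d$, over any finite field, that realizes $\Gamma$ with error $1/6$ has length
\[
S>c\left(\frac{2^n}{n^2}\right)^{1/(d+3)}-14.
\]
Its information ratio is at least $S/n$.
\end{sectheorem}

The same bound on the length holds for schemes of total degree $d$ with secrets in $\F_q^\kappa$, since we can set all but one coordinate of the secret to zero.

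For the rest of the section, fix $S,d\ge1$ and put
\[
u=S+13,\qquad D=(u+1)d^u,\qquad Q=4D^{2u},\qquad w=\binom{u+d}{d},\qquad v=Sw.
\]
Note that $\log D\le u\log(2d)$ and that $w=\prod_{i=1}^u\frac{d+i}{i}\le\prod_{i=1}^u\frac{d(i+1)}{i}=D$.

Call a scheme \emph{reduced} if it is a scalar scheme of total degree $d$ and length $S$ that uses $S+12$ random elements. Its coordinates are polynomials $G_1,\dots,G_S$ in the $u$ variables $x=(s,r)$, and they have $v$ coefficients in all. We set $G_0=s$. The \emph{independence family} of the scheme consists of the sets $I\subseteq\{0,\dots,S\}$ for which $(G_i)_{i\in I}$ is algebraically independent.

We use two lemmas. The first is a version, for statistical and non-ideal schemes, of the connection to algebraic matroids in \cite{BFM25}. See also \cite{DGW09} for the relation between entropy and algebraic rank.

\begin{seclemma}\label{lem:algebraic}
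Suppose that a reduced scheme $P$ over $\F_q$, with $q\ge Q$, realizes $\Gamma$ with error $1/4$. Then $T\in\Gamma$ if and only if $s$ is algebraic over the field generated over $\F_q$ by the coordinates of $P_T$.
\end{seclemma}

\begin{seclemma}\label{lem:families}
Over all finite fields together, reduced schemes have at most $2^{O(vu^2\log(2d))}$ independence families.
\end{seclemma}

Given these lemmas, the theorem follows by counting.

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
We count the access structures that have a scalar scheme of total degree $d$, error $1/6$ and length at most $S$. Pad the scheme with zero coordinates to length exactly $S$. Apply Theorem~\ref{thm:randomness} with $|K|=q$, $\delta=1/32$ and $\ell=S+12$. The result is a reduced scheme with error $1/6+1/16<1/4$. There are at most $n^S$ ways to assign its coordinates to the parties. Fix one.

A scheme with error $1/4$ determines its access structure, because $\Delta_T\ge1/2$ for authorized sets and $\Delta_T\le1/4$ for the others. So the fields with $q<Q$ account for at most $Q^{v+1}$ access structures. For $q\ge Q$, Lemma~\ref{lem:algebraic} shows that the independence family determines the access structure, and Lemma~\ref{lem:families} counts these families.

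We have $\log Q=O(u^2\log(2d))$ and $v\le S(u+1)^d$. Hence, for $d\le n$, the logarithm of the total count is
\[
O\big(S\log n+vu^2\log(2d)\big)\le C\,n\,(S+14)^{d+3}
\]
for an absolute constant $C\ge1$. Put $c=(4C)^{-1/4}$. If $S+14\le c\,(2^n/n^2)^{1/(d+3)}$, then this logarithm is at most $2^n/(4n)\le M_n/2$. Sum over $d\le n$ and compare with Fact~\ref{fact:many}. For $d>n$ the claimed bound is negative.
\end{proof}

Both lemmas rest on a degree bound for algebraic relations. It is a weak form of a classical theorem of Perron, and we include the short proof.

\begin{secclaim}\label{cl:relation}
Let $g=(g_1,\dots,g_\rho)$ and $f$ be polynomials of degree at most $d$ in $\F_q[x_1,\dots,x_u]$. Suppose that $g$ is algebraically independent and that $f$ is algebraic over $\F_q(g)$.
\begin{enumerate}
\item There is a nonzero polynomial $A$ of degree at most $D$ with $A(g,f)=0$.
\item There are sets $\Lambda(y)\subseteq\F_q$ of size at most $D$, one for each $y\in\F_q^\rho$, such that $f(x)\in\Lambda(g(x))$ for all but a $dD/q$ fraction of $x\in\F_q^u$.
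\end{enumerate}
\end{secclaim}

\begin{proof}
By Fact~\ref{fact:trans}, some $u-\rho$ variables $x_J$ extend $g$ to a transcendence basis. Consider all monomials of degree at most $D$ in the $u+1$ polynomials $g,x_J,f$. Each has degree at most $dD$ in $x$. Their number is
\[
\binom{D+u+1}{u+1}=(d^u+1)\binom{D+u}{u}>d^u\binom{D+u}{u}\ge\binom{dD+u}{u}.
\]
They are therefore linearly dependent, so $B(g,x_J,f)=0$ for some nonzero $B$ of degree at most $D$. The variables $x_J$ are algebraically independent over $\F_q(g)$, and hence over $\F_q(g,f)$. View $B$ as a polynomial in the arguments corresponding to $x_J$. Each of its coefficients must then vanish at $(g,f)$. Take $A$ to be a nonzero coefficient.

For the second part, write $A(Y,Z)=\sum_jA_j(Y)Z^j$ and choose $j$ with $A_j\ne0$. Since $g$ is algebraically independent, $A_j(g)$ is a nonzero polynomial in $x$, of degree at most $dD$. Let $\Lambda(y)$ be the set of roots of $A(y,Z)$ if $A_j(y)\ne0$, and the empty set otherwise. Then $f(x)\in\Lambda(g(x))$ whenever $A_j(g(x))\ne0$, and Fact~\ref{fact:sz} completes the proof.
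\end{proof}

We now show that, over a large field, algebraic dependence decides which sets are authorized.

\begin{proof}[Proof of Lemma~\ref{lem:algebraic}]
Let $g=(g_1,\dots,g_\rho)$ be a maximal algebraically independent family among the coordinates of $P_T$. Every coordinate of $P_T$ is algebraic over $\F_q(g)$. So $s$ is algebraic over these coordinates exactly when it is algebraic over $\F_q(g)$. Let $x=(s,r)$ be uniform in $\F_q^u$.

\medskip\noindent\textbf{Case 1.} \emph{The secret $s$ is algebraic over $\F_q(g)$.}
Claim~\ref{cl:relation} gives sets $\Lambda(y)$ with
\[
\Pr[s\in\Lambda(g(s,r))]\ge1-dD/q\ge3/4.
\]
Suppose that $T\notin\Gamma$. Then for each value of $s$, the distribution of $g(s,r)$ is within $1/4$ of that of $g(0,r)$. Since $s$ is independent of $g(0,r)$,
\[
\Pr[s\in\Lambda(g(s,r))]\le\Pr[s\in\Lambda(g(0,r))]+1/4\le D/q+1/4\le1/2.
\]
This is a contradiction, so $T\in\Gamma$.

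\medskip\noindent\textbf{Case 2.} \emph{The secret $s$ is transcendental over $\F_q(g)$.}
Extend $(g,s)$ to a transcendence basis by $u-\rho-1$ variables $x_J$. Apply the second part of Claim~\ref{cl:relation} to each coordinate of $P_T$, over $g$. Apply it also to each of the $u$ variables, over $(g,s,x_J)$. Call $x$ \emph{good} if it is exceptional in none of these applications. The fraction of points that are not good is at most $(S+u)dD/q\le D^{2u}/q$.

Fix any function $\Rec$. We count the good points $x$ with $\Rec(P_T(x))=s$. There are at most $q^\rho$ choices for $g(x)$, and then at most $D^S$ choices for $P_T(x)$. This determines $s$. There are $q^{u-\rho-1}$ choices for $x_J$, and then at most $D^u$ choices for $x$. So there are at most $q^{u-1}D^{2u}$ such points, and
\[
\Pr[\Rec(P_T(x))=s]\le2D^{2u}/q\le1/2.
\]
An authorized set would succeed with probability at least $3/4$. Hence $T\notin\Gamma$.
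\end{proof}

It remains to count independence families. We follow the triangularity argument of R\'onyai, Babai and Ganapathy \cite{RBG01}, together with Nelson's use of integer subset sums to treat all characteristics at once \cite{Nel18}. The matrices below have too many minors for us to apply their bounds directly, so we select one minor for each independent set.

\begin{proof}[Proof of Lemma~\ref{lem:families}]
Regard the $v$ coefficients of $G_1,\dots,G_S$ as indeterminates $\gamma$. For $I\subseteq\{0,\dots,S\}$, let $W_I(\gamma)$ be the matrix whose rows are the coefficient vectors of the products $\prod_{i\in I}G_i^{\alpha_i}$ with $\sum_i\alpha_i\le D$. It has at most $R=(D+1)^{S+1}$ rows.

Specialize $\gamma$ in any finite field. If $(G_i)_{i\in I}$ is algebraically independent, then $W_I$ has full row rank. If it is dependent, apply the first part of Claim~\ref{cl:relation} to a maximal independent subfamily and one further member. This gives a linear dependence among the rows. So $I$ is independent exactly when $W_I$ has full row rank.

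Define the \emph{norm} of an integer polynomial to be the sum of the absolute values of its coefficients. The norm is submultiplicative. Each entry of $W_I$ is an integer polynomial in $\gamma$ of degree at most $D$ and norm at most $w^D$. A minor that uses all the rows therefore has degree at most $RD$ and norm at most $R!\,w^{RD}\le(Rw)^{RD}$. Put $E=2^{S+1}RD$, and note that $Rw\le E$.

For each independence family $\cI$, fix a field and a coefficient vector $\gamma_\cI$ that give rise to it. For each $I\in\cI$, choose a minor of $W_I$ that uses all the rows and is nonzero at $\gamma_\cI$. Let $\pi_\cI\in\mathbb{Z}[\gamma]$ be the product of these minors. It has degree at most $E$ and norm at most $E^E$. Moreover,
\begin{equation}\label{eq:triangular}
\pi_\cI(\gamma_\cI)\ne0,\qquad\text{and}\qquad\pi_\cI(\gamma_\cJ)\ne0\ \text{ implies }\ \cI\subseteq\cJ.
\end{equation}

Let $Z$ be the number of independence families. We claim that the $2^Z$ subset sums of the polynomials $\pi_\cI$ are distinct. Otherwise there is a relation $\sum_\cI e_\cI\pi_\cI=0$ with $e_\cI\in\{-1,0,1\}$, not all zero. Choose $\cJ$ minimal under inclusion subject to $e_\cJ\ne0$, and evaluate the relation at $\gamma_\cJ$. By \eqref{eq:triangular}, only the term $\pm\pi_\cJ(\gamma_\cJ)$ survives, and it is nonzero. This proves the claim.

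Trivially $Z\le2^{2^{S+1}}\le2^E$. So each subset sum has degree at most $E$ and coefficients of absolute value at most $(2E)^E$. There are at most $(E+1)^v$ monomials of degree at most $E$ in $\gamma$. Hence
\[
2^Z\le\big(2(2E)^E+1\big)^{(E+1)^v}\le2^{(E+1)^{v+2}},
\]
which gives $Z\le(E+1)^{v+2}$. The lemma follows because $\log(E+1)=O(u^2\log(2d))$.
\end{proof}

\section{Open problems}\label{sec:open}

Several questions about polynomial sharing remain.

\begin{enumerate}
\item Prove an unconditional exponential lower bound for an explicit access structure, even for $d=2$.

\item Determine the correct exponent for $d\ge3$. A first case is whether every $f:[N]^2\to\zo$ has a cubic CDS protocol with communication $N^{1/4+o(1)}$. Can the exponent $1/(d+3)$ in Theorem~\ref{thm:ratio} be improved to $1/(d+1)$?

\item Prove an exponential bound on the information ratio of degree $d$ schemes whose secrets are arbitrarily long vectors. The hard access structures would have to be atypical.

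\item Theorem~\ref{thm:randomness} preserves perfect correctness, but the resulting privacy is only statistical. Can every perfect constant-degree scheme be replaced by a perfect one, of the same degree and length, that uses $\poly(S)$ random field elements?
\end{enumerate}

\end{document}
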